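# No finite set of boundary measurements identifies all smooth conductivity inclusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the recovery of an inclusion $D$ of known conductivity $k\ne1$ from boundary measurements for $\operatorname{div}((1+(k-1)\chi_D)\nabla u)=0$. In every dimension $n\ge2$, and for every finite family of applied voltages or currents, we construct arbitrarily many distinct smooth inclusions, each diffeomorphic to a ball, with exactly the same Cauchy data. This answers negatively the uniqueness question for one measurement and Alessandrini's inclusion problem with finite data.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain, and fix $k>0$, $k\ne1$. For $D\Subset\Omega$ consider
$$\operatorname{div}(\sigma_D\nabla u)=0,\qquad \sigma_D=1+(k-1)\chi_D. \tag{1}$$
A *measurement* prescribes a Dirichlet datum in $H^{1/2}(\partial\Omega)$, or a mean-zero Neumann datum in $H^{-1/2}(\partial\Omega)$, and records the other Cauchy datum on all of $\partial\Omega$. Deckelnick, Elliott and Styles [8] reconstruct piecewise constant coefficients from one experiment by a phase field method. Behind such methods lies the question whether one boundary measurement, or finitely many, can determine $D$.

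**Previous results.**

- The full Dirichlet-to-Neumann map determines an inclusion with connected complement (Isakov [13]).
- One or two suitable measurements determine convex polyhedra, polygons or balls within these classes [9, 4, 17, 14].
- Local uniqueness and stability results for one measurement are in [6, 3].
- Harrach [11] recently proved that one generic current distinguishes all conductivities that are piecewise polynomial on finite polyhedral subdivisions. Alberti, Sanna and Santacesaria [1] proved a similar result for finite-dimensional classes of $W^{2,\infty}$ conductivities when $n\ge3$.
- Non-uniqueness is known for one measurement when $k$ is also unknown [15], and for the related inverse potential problem [16, 5].

For general inclusions with known $k$, even the one-measurement problem has remained open; see [18]. Alessandrini [2, Problem 3.2] asked whether a smooth simply connected planar inclusion is determined by two voltages that map $\partial\Omega$ homeomorphically onto a convex curve. He also raised the question of which data to use in higher dimensions. We show that no finite choice works.

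**Theorem 1.** *Fix any finite family of Dirichlet data, or any finite family of Neumann data. Let $B\subset\Omega$ be a ball and let $m\ge2$. There are $m$ distinct $C^\infty$ domains $D_1,\dots,D_m\Subset B$, each with closure diffeomorphic to a closed ball, such that for each datum in the family the $m$ solutions of (1) coincide in $\Omega\setminus B$ (up to constants in the Neumann case).*

Thus Isakov's theorem has no finite-data version, and Harrach's theorem does not extend from polyhedral to smooth interfaces. With boundary observations, the fidelity term of [8] can vanish at arbitrarily many smooth partitions, whatever current is applied. Our inclusions depend on the data and are far from convex. We make no claim about convex inclusions.

**Idea of the proof.** We surround a small core by many concentric shells, which we call a *shield*. By deforming the shield and the core one can reproduce, for finitely many incident fields at once, the exterior effect of any small disturbance inside the shield. We build $m$ such configurations with the same data but with different centres, so that their shields cross. Thin channels and tubes then turn each configuration into a topological ball. The surgery on each one takes place inside all the other shields, which can therefore imitate its effect, and a fixed point argument makes the imitation exact.

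The use of overlapping annuli is inspired by counterexamples for the inverse potential problem, such as Sakai's [16]. The main difficulty here is that the deformation must be controlled with no loss in the domain of analytic continuation. Lemma 2 provides this control.

## 2. The direct problem

Put $\alpha=(n-2)/2$, $s=\alpha+2$, $E=x\cdot\nabla$ and $B_r=B(0,r)$. Let $\Phi$ be the fundamental solution of $-\Delta$. Dot products of complex vectors are bilinear, and $\zeta\ne0$ is *null* if $\zeta\cdot\zeta=0$. "Polynomial" always means harmonic polynomial.

We work in $\mathbb R^n$ until the last section. Let $D$ be a bounded smooth open set and let $h$ be harmonic in a ball containing $\overline D$. By Lax–Milgram, (1) has a unique solution $u_D[h]=h+w$ whose *scattered field* $w$ is harmonic off $\overline D$ and $O(|x|^{1-n})$. We call $h$ the *incident field* and $u_D[h]$ the *total field*. Set
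$$\mathcal B_D(h,v)=(k-1)\int_D\nabla u_D[h]\cdot\nabla v,\qquad [f,g]=\int(g\,\partial_\nu f-f\,\partial_\nu g)\,dS,$$
where the last integral is over a sphere enclosing $D$. For harmonic $v$, Green's formula gives $\mathcal B_D(h,v)=[w,v]$. Hence the values of $\mathcal B_D(h,\cdot)$ on polynomials determine $w$ outside any ball containing $D$.

Testing the equation of each scattered field with the other gives
$$\mathcal B_{D'}(h,v)-\mathcal B_D(v,h)=\int(\sigma_{D'}-\sigma_D)\nabla u_{D'}[h]\cdot\nabla u_D[v]. \tag{2}$$
In particular $\mathcal B_D$ is symmetric, and it is continuous under convergence of $D$ in measure. We also use two classical facts.

**(F1) Shape derivative** (see [12]). If an interface moves with normal velocity $\vartheta$ from its side $-$ towards its side $+$, the derivative of $\mathcal B_D(h,v)$ is
$$\int(\sigma_--\sigma_+)\,\vartheta\,\nabla u_D[h]_+\cdot\nabla u_D[v]_-\,dS.$$
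This follows from (2) and piecewise $C^1$ regularity.

**(F2) Small balls** (see [7]). Add to $D$ balls of volumes $t_q$ centred at distinct points $y_q\notin\overline D$, and call the result $D_t$. Put $c_*=n(k-1)/(k+n-1)$. As $t\to0$,
$$\partial_{t_q}\mathcal B_{D_t}(h,v)\to c_*\nabla u_D[h](y_q)\cdot\nabla u_D[v](y_q).$$
For one ball, centred at $y$, we have away from $y$
$$u_{D_t}[h]=u_D[h]+tc_*\nabla u_D[h](y)\cdot\nabla\Phi(\cdot-y)+r_t+o(t),$$
where $r_t=O(t)$ is harmonic near $y$. These estimates hold in piecewise $C^1$ norms, uniformly for bounded $h,v$. They follow from (F1) and the explicit solution for a ball.

## 3. Multiplication on spheres

Fix $R\in(1,5/4)$; its value is chosen in Section 6. Call an open convex set $K$ *admissible* if $B_1\subset K\subset B_R$. The function $d=\operatorname{dist}(\cdot,\partial K)$ is concave on $K$, and $d(0)\ge1$.

Let $H(K)$ be the Banach space of complex harmonic functions on $K$ with $\|g\|=\sup d^s|g|<\infty$. Let $\mathcal V(K)$ be the space of harmonic functions modulo constants with $\nabla g\in H(K)^n$, normed by $\|\nabla g\|$.

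For $c>0$ we have $(E+c)^{-1}g=\int_0^1t^{c-1}g(tx)\,dt$. Since $d(tx)\ge td(x)+1-t$, this operator gains one power of $d$, whereas a derivative loses one. Thus $(E+c)^{-1}$ is compact on $H(K)$, and the operators
$$A_\beta=(2E+n)^{-1}\partial_\beta,\qquad A'_\beta=x_\beta-|x|^2A_\beta,\qquad X^\rho_\beta=A'_\beta+\rho A_\beta\qquad(1\le\beta\le n)$$
are bounded on $H(K)$. They preserve harmonicity, because $\Delta(|x|^2g)=2(2E+n)g$ for harmonic $g$. Note that $X^\rho_\beta g=x_\beta g$ on the sphere $|x|^2=\rho$.

Write $g=\sum g_l$ for the homogeneous expansion at $0$, and put
$$Jg=\sum_{l\ge1}\frac{g_l}{4(l+\alpha)}=\frac14\int_0^1t^{\alpha-1}(g(tx)-g(0))\,dt.$$
Since $\nabla J=A/2$, the operator $J:H(K)\to\mathcal V(K)$ is bounded, and $J$ is compact on $\mathcal V(K)$.

For $y\in B_1$ put $\delta_y=1-|y|$, $\ell(x)=|x-y|+\delta_y$ and
$$\|g\|_y=\sup_K\frac{d^s|g|}{\ell+d}.\qquad\text{Then}\quad c\|g\|\le\|g\|_y\le\delta_y^{-1}\|g\|. \tag{3}$$

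**Lemma 2.** *There are $\varepsilon_0\in(0,R^2-R)$ and $C$, depending only on $n$ and $R$, with the following property. For admissible $K$ and $y\in B_1$ there are operators $Q_y(\rho)$ on $H(K)$, holomorphic in $|\rho-R^2|<\varepsilon_0$, with*
$$\|Q_y(\rho)g\|_y\le C\delta_y^{-1/2}\|g\|_y .$$
*They commute with restriction to smaller admissible sets. If $K=B_R$ and $\rho\in I:=(R^2-\varepsilon_0,R^2)$, then $Q_y(\rho)g=g/|x-y|$ on the sphere $|x|^2=\rho$.*

*Proof.* Let $y'=\theta y$ with $0\le\theta\le1$, and $\delta'=1-|y'|$. We first construct the analogous operator $T_{y'}$ for $|x-y'|^{-2}$. For $x\in K$ and $0<t\le1$ put $\xi=x-y'$, $L=\rho-|y'|^2$ and
$$q_t=1-\frac{2(1-t)y'\cdot\xi}{L}+\frac{(1-t)^2|y'|^2|\xi|^2}{L^2},\qquad x_t=y'+\frac t{q_t}\Big(\xi-\frac{(1-t)|\xi|^2}{L}y'\Big).$$

*Location of $x_t$.* Using $2y'\cdot\xi=L-(\rho-|x|^2)-|\xi|^2$, we find
$$q_t=t+\frac{t(1-t)|\xi|^2}{L}+(1-t)\Big(\frac{\rho-|x|^2}{L}+\frac{(1-t)\rho|\xi|^2}{L^2}\Big).$$
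Let $\lambda_1,\lambda_0,\lambda_2$ be these three summands divided by $q_t$. Then $x_t=\lambda_1x+\lambda_2y'$.

Take first $\rho=R^2$, and denote this point by $\bar x_t$. The summands are nonnegative, so $\bar x_t$ is a convex combination of $x$, $y'$ and $0$. Also
$$q_t-t\ge(1-t)\frac{R^2-|x|^2+|\xi|^2}{L}\ge(1-t)\frac{(R-1)^2}{L},$$
so $q_t$ is bounded above and below. Now $d$ is concave, $\ell$ is convex, $\ell(y')=\delta'$ and $\ell(0)=1$. Therefore
$$d_t:=d(\bar x_t)\ge\lambda_1d(x)+\lambda_2\delta'+\lambda_0\ge c\big(td(x)+(1-t)\delta'\big),\qquad \ell(\bar x_t)\le Ct\,\ell(x)+d_t. \tag{4}$$

For complex $\rho$ near $R^2$ we have $\partial_\rho q_t=O((1-t)|\xi|)$. Hence
$$|x_t-\bar x_t|\le C\varepsilon_0\,t(1-t)|\xi|^2\le C\varepsilon_0d_t .$$
A bounded harmonic function on a real ball extends holomorphically, with a comparable bound, to a concentric complex ball of comparable radius. So for small $\varepsilon_0$ the function $G_t(x)=t^\alpha q_t^{-\alpha}g(x_t)$ is well defined and holomorphic in $\rho$. As $\nabla_xx_t=O(t)$,
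$$|(E+\alpha)G_t|\le C\|g\|_y\,t^\alpha\Big(\alpha+\frac t{d_t}\Big)\frac{t\,\ell(x)+d_t}{d_t^{\,s}}. \tag{5}$$

*The operator $T_{y'}$.* For real $\rho$, the map $g\mapsto G_t$ is the conjugate, under the Kelvin transform $\eta=\xi/|\xi|^2$, of the dilation
$$f(\eta)\mapsto t^{-\alpha}f\big(y'/L+(\eta-y'/L)/t\big).$$
Thus $G_t$ is harmonic, and by analytic continuation it is harmonic for complex $\rho$ too. Moreover $t\partial_tG_t=\mathcal ZG_t$ for a first-order operator $\mathcal Z$ independent of $t$. Differentiating at $t=1$ gives
$$L\mathcal Z=(L-2y'\cdot\xi)(\xi\cdot\nabla+\alpha)+|\xi|^2y'\cdot\nabla ,$$
which equals $|\xi|^2(E+\alpha)$ on $|x|^2=\rho$. For $n\ge3$ define
$$T_{y'}g=L^{-1}\int_0^1(E+\alpha)G_t\,\frac{dt}t .$$
On the sphere this equals $|\xi|^{-2}(G_1-G_{0+})=|\xi|^{-2}g$. For $n=2$ we have $G_{0+}=g(y')$, and we add to the definition the term
$$\frac{g(y')}{L}\cdot\frac{\rho^2-|x|^2|y'|^2}{\rho^2-2\rho\,x\cdot y'+|x|^2|y'|^2}.$$
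This term is harmonic, is bounded by $C\|g\|_y/\delta'$, and equals $g(y')|\xi|^{-2}$ on the circle.

Combine (4) and (5) with the identity
$$\int_0^1\frac{t^{\gamma-1}\,dt}{(td+(1-t)\delta')^{\gamma+1}}=\frac1{\gamma\,d^\gamma\delta'}$$
for $\gamma=\alpha,\alpha+1,\alpha+2$; the first value is needed only when $\alpha>0$. The result is $\|T_{y'}g\|_y\le C\|g\|_y/\delta'$.

*The square root.* On $|x|^2=\rho$ we have $|x-\theta y|^2/\theta=|x-y|^2+\lambda$, where $\lambda=(1-\theta)(\rho-\theta|y|^2)/\theta$. Substituting this in $a^{-1/2}=\pi^{-1}\int_0^\infty\lambda^{-1/2}(a+\lambda)^{-1}d\lambda$ shows that
$$Q_y(\rho)=\frac1\pi\int_0^1\frac{\rho-\theta^2|y|^2}{\sqrt{\theta(1-\theta)(\rho-\theta|y|^2)}}\;T_{\theta y}\,d\theta$$
has the required trace. Its norm is at most
$$C\int_0^1\frac{d\theta}{\sqrt{\theta(1-\theta)}\,(1-\theta|y|)}=C\pi\,\delta_y^{-1/2}.$$
Pointwise holomorphy and uniform bounds give holomorphy in operator norm. The formulas do not involve $K$. ∎

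**Functions of $X^\rho$.** Let $\Sigma_\kappa=\{\kappa<|x|<1/\kappa\}$. A harmonic function on $\Sigma_\kappa$ with zero flux has an expansion
$$g=\sum_{l\ge0}g_l+\sum_{l\ge1}(x\cdot x)^{-l-\alpha}g'_l$$
in homogeneous polynomials. We call the two sums its *regular* and *decaying* parts. With operator norms taken on $H(B_1)$, put
$$C_0=1+\sum_\beta(\|A'_\beta\|+2\|A_\beta\|),\qquad \mathcal W=\{z\in\mathbb C^n:|z|<C_0,\ \operatorname{Re}z\cdot z>1/8\}.$$
The sum of the moduli of the coefficients of $g_l$ is at most $C_n^l\sup_{B_1}|g_l|$. So we can fix $\kappa\in(0,1/10)$, **depending only on $n$**, such that the expansion converges in two further senses. It defines a holomorphic function on $\mathcal W$, and it defines an operator $g(X^\rho)$ on $H(B_1)$ for $1\le\rho\le2$. Both depend continuously on $g$ for locally uniform convergence in $\Sigma_\kappa$.

## 4. Shields

Let $M$ be even and let $\rho_1<\dots<\rho_M$ lie in $I$. The corresponding *shield* is
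$$S=\bigcup_{i\text{ even}}\{\rho_{i-1}<|x|^2<\rho_i\}.$$
The spheres $\Gamma_i=\{|x|^2=\rho_i\}$ separate layers numbered $0,\dots,M$ from the inside. Their conductivities are $\sigma_i=1$ for even $i$ and $\sigma_i=k$ for odd $i$. *Thinning* the shield means letting $\rho_{i-1}\uparrow\rho_i$ for all even $i$.

A *core* is a smooth open set $U\Subset B_{\kappa/2}$. We write $u^{(i)}$ for the restriction of $u$ to layer $i$ (outside the core), and for its harmonic continuation. Let $\mathcal K_\rho g(x)=(\rho/|x|^2)^\alpha g(\rho x/|x|^2)$ denote the Kelvin transform.

**Lemma 3.** *Fix $M$.*

*(a) Let $\kappa'\le\kappa/2$ and let $g$ be harmonic on $\Sigma_{\kappa'}$ with zero flux. There is a solution $u$ of (1) with $D=S$ and $u^{(0)}=g$, and another with $u^{(M)}=g$. In both cases all $u^{(i)}$ extend to $\Sigma_{2\kappa'}$, with locally uniform bounds in terms of $g$ that are independent of the radii. Under thinning, $u^{(i)}\to g$ there for even $i$.*

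*(b) Let $u=u_{U\cup S}[h]$ with $h$ a polynomial, or let $u$ be the difference of two such fields with different cores. Then $u^{(0)}$ extends to $\Sigma_{\kappa/2}$. It is locally bounded there by $C\|u\|_{H^1(B_2)}$, with $C$ independent of the radii.*

*Proof.* (a) Separate variables, and let $a$, $b$ be the regular and decaying parts. Crossing $\Gamma_i$ replaces $a$ by a combination of $a$ and $\mathcal K_{\rho_i}b$, and $b$ by a combination of $b$ and $\mathcal K_{\rho_i}a$. The coefficients depend only on the degree, $n$ and $k$, and are bounded.

Going outwards, after crossing $\Gamma_i$ the two parts converge for $|x|<1/\kappa'$ and $|x|>\rho_i\kappa'$ respectively. Going inwards, they converge for $|x|<\rho_i/(2\kappa')$ and $|x|>2\kappa'$. In each degree, the transfer across a shell tends to the identity under thinning. Dominated convergence finishes the proof.

(b) Consider a spherical harmonic coefficient $f(r)$ of $u$, of degree $l>\deg h$. It decays at infinity, so the energy identity on $|x|>1$ gives $f(1)f'(1)\le0$. For $\kappa/2<r\le1$ write $f=ar^l+br^{-l-2\alpha}$. The inequality reads $(a+b)(la-(l+2\alpha)b)\le0$, whence $|a|\le n|b|$. For fixed $r\in(\kappa/2,1)$ and large $l$, it follows that $|a|+|b|\le Cr^l|f(r)|$. ∎

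We now deform the shield. For a real measure $\mu$ on $\overline B_1$ put
$$P_\mu(x)=\int\delta_y^s\,|x-y|^{-n}\,d\mu(y),\qquad |x|>1.$$
Given $\mu_1,\dots,\mu_M$ of small total variation, replace $\Gamma_i$ by the nearby surface $|x|^2=\rho_i+P_{\mu_i}(x)$. Let the core $U_t$ be the image of $U$ under a smooth family of diffeomorphisms supported in $B_{\kappa/2}$, where $t$ is a finite-dimensional parameter and $U_0=U$. The resulting family of sets $D(p)$, for $p=(\mu_1,\dots,\mu_M,t)$ near $0$, is a *configuration*.

Let $V$ be the closure of the real polynomials in $\mathcal V(B_1)$.

**Proposition 4.** *(a) The map $(p,h)\mapsto\mathcal B_{D(p)}(h,\cdot)$ is $C^1$ with values in $V^*$, for $p$ near $0$ and $h$ bounded and harmonic on $B_3$.*

*(b) Let $e$ be a unit vector and let $K_e$ be the interior of the convex hull of $B_1\cup\{Re\}$. There is a neighbourhood $\mathcal N$ of $\overline B_{1/2}\cup[0,\sqrt{\rho_M}\,e]$ such that, for all small $p$ and all polynomials $v$,*
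$$\|\nabla u_{D(p)}[v]\|_{L^\infty(\mathcal N)}\le C\|v\|_{\mathcal V(K_e)} .$$

*Proof.* Let $K$ be one of $B_1$, $K_e$, $B_R$.

*Step 1: spaces of decaying parts.* Choose
$$1=\tau_0<\rho_1<\tau_1<\dots<\rho_M<\tau_M\quad\text{with}\quad \tau_i<R\sqrt{\rho_i}\ \ (i\ge1).$$
Let $\mathcal O_\tau$ be the space of functions $\mathcal K_\tau g$, where $g$ is bounded and harmonic on $K$ with $g(0)=0$. Its norm is $\sup_K|g|$. For $\tau'>\tau$, the identity, $E$ and $\partial_\beta$ map $\mathcal O_\tau$ boundedly into $\mathcal O_{\tau'}$, by interior estimates.

We have $\mathcal K_\rho\mathcal K_\tau g(x)=(\tau/\rho)^\alpha g(\tau x/\rho)$, and a real contraction maps $\overline K$ into $K$. Hence, for $\varepsilon$ small and complex $\rho$ with $|\rho-\rho_i|\le\varepsilon$:

- $\mathcal K_\rho$ maps elements of $\mathcal O_{\tau_{i-1}}$, and their images under $E$ and $\partial_\beta$, compactly to bounded harmonic functions on $K$;
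- $\mathcal K_\rho J$ maps $H(K)$ boundedly into $\mathcal O_{\tau_i}$.

These maps are holomorphic in $\rho$.

*Step 2: layer potentials.* Let $g=a+b$ with $a\in\mathcal V(K)$ and $b\in\mathcal O_{\tau_{i-1}}$. Put $E_y=(x-y)\cdot\nabla$ and $g^y=E_ya+\mathcal K_\rho E_yb$. Then $\|g^y\|_y\le C(\|a\|+\|b\|)$. For $|\rho-\rho_i|=\varepsilon$ define
$$W(\rho)=\Big(\rho-\rho_i-\int\delta_y^sQ_y(\rho)^n\,d\mu_i(y)\Big)^{-1}\Big(2g^0+n\int\delta_y^sQ_y(\rho)^{n+2}g^y\,d\mu_i(y)\Big).$$
Since $s=n/2+1$, Lemma 2 and (3) bound the first integral by $C\|\mu_i\|$ as an operator on $H(K)$. They bound the second in $H(K)$ by $C\|\mu_i\|(\|a\|+\|b\|)$. Thus
$$\mathcal I_ig=\frac1{2\pi\mathrm i}\oint JW(\rho)\,d\rho\in\mathcal V(K),\qquad \mathcal E_ig=\frac1{2\pi\mathrm i}\oint\mathcal K_\rho JW(\rho)\,d\rho\in\mathcal O_{\tau_i}$$
define bounded operators that depend analytically on small $\mu_i$.

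We claim that for $K=B_R$ these are the interior part (modulo constants) and the exterior part of the single layer potential of $\partial_\nu g$ on the deformed $\Gamma_i$. Put $\Psi=|x|^2-\rho_i-P_{\mu_i}$. By Lemma 2 and analytic continuation in $\rho$, the function $W(\rho)$ equals $\nabla\Psi\cdot\nabla g/\Psi$ at the points $\sqrt\rho\,\omega$, $\omega\in\mathbb S^{n-1}$. For each $\omega$, Rouché's theorem shows that $\Psi(\sqrt\rho\,\omega)$ has exactly one zero in the disc, and this zero is real and simple. By the residue theorem, the single layer potential at a point $x$ near $0$ or $\infty$ is
$$\frac1{2\pi\mathrm i}\oint\int_{\mathbb S^{n-1}}\Phi(x-\sqrt\rho\,\omega)\,W(\rho)(\sqrt\rho\,\omega)\,\frac{\rho^\alpha}2\,d\omega\,d\rho .$$
Expand in spherical harmonics. Near $0$ the inner integral is $JW$ plus a constant. Near $\infty$ it is $\mathcal K_\rho JW$ plus a multiple of $\Phi$. The multiples of $\Phi$ integrate to zero because $g$ has zero flux. This proves the claim.

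*Step 3: recursion.* Given $a_0\in\mathcal V(K)$, let $b_0\in\mathcal O_{\tau_0}$ be the field scattered by $U_t$ from the incident field $a_0$. The map $a_0\mapsto b_0$ is compact. Pulling back by the diffeomorphisms shows that it is $C^1$ in $t$ in operator norm. With $c_i=1-\sigma_{i-1}/\sigma_i$, define
$$a_i=a_{i-1}-c_i\mathcal I_i(a_{i-1}+b_{i-1}),\qquad b_i=b_{i-1}+c_i\mathcal E_i(a_{i-1}+b_{i-1}).$$
For $K=B_R$, Step 2 and the jump relations show that the function equal to $a_i+b_i$ in layer $i$ is $u_{D(p)}[a_M]$, for suitable additive constants.

Now let $p=0$. Then $\mathcal I_ia=2JEa=\frac12a-2\alpha Ja$, so
$$a_i=\prod_{j\le i}(1-c_j/2)\,a_0+(\text{compact operator})\,a_0, \tag{6}$$
and no factor vanishes. Thus $a_0\mapsto a_M$ is Fredholm of index zero on $\mathcal V(K)$.

It is also injective. Indeed $a_M=\sum_lm_l(a_0)_l+a'$, where the numbers $m_l$ tend to a nonzero limit and $a'$ is generated by $b_0$. By Lemma 3(a), $a'$ is harmonic on $B_2$. If $a_M$ is constant, the series of $a_0$ therefore converges on $B_2$. Then $a_0\in\mathcal V(B_R)$ generates a total field with constant incident field, so $a_0$ is constant.

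*Step 4: conclusion.* For small $p$ the map $a_0\mapsto a_M$ is therefore invertible on all three spaces, and the inverses are compatible with restriction. So the parts $a_i[v]$, $b_i[v]$ of $u_{D(p)}[v]$ are bounded linear functions of $v\in\mathcal V(K)$, and they are $C^1$ in $p$.

For (a), take $K=B_1$ and use $\mathcal B_{D(p)}(h,v)=[b_M[v],h]$ on $|x|=2$.

For (b), take $K=K_e$ and a sufficiently small neighbourhood $\mathcal N\Subset K_e$. Each $\nabla a_i$ is bounded on $\mathcal N$. If $x\in\mathcal N$ lies in layer $i\ge1$, then $\tau_ix/|x|^2$ stays in a compact subset of $K_e$, because $\tau_i<R\sqrt{\rho_i}$. This bounds $\nabla b_i(x)$. In layer $0$ the field is $u_{U_t}[a_0]$, and piecewise $C^1$ regularity applies. ∎

At $p=0$, the proof defines for every $v\in V$ a total field $\hat v=u_U[a_0[v]]$ on $B_1$. The map $v\mapsto a_0[v]$ is injective.

## 5. The linearisation

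From now on $h=(h_1,\dots,h_N)$ is a fixed tuple of real polynomials, linearly independent modulo constants. For a configuration and a tuple $\tilde h$ of harmonic functions, define $F(p,\tilde h)\in(V^N)^*$ by
$$F(p,\tilde h)(v)=\sum_j\mathcal B_{D(p)}(\tilde h_j,v_j).$$
By symmetry of $\mathcal B$, this functional annihilates
$$Z(\tilde h)=\{\Theta\tilde h:\Theta\in\mathbb R^{N\times N},\ \Theta^T=-\Theta\}.$$
We call the configuration *flexible* if $\partial_pF(0,h)$ maps onto the annihilator $Z(h)^\perp$.

Let $u=u_{D(0)}[h]$. By (F1), $\partial_pF(0,h)$ is the adjoint of a bounded operator
$$\mathcal T:V^N\to C(\overline B_1)^M\times\mathbb R^{\dim t}.$$
For polynomial $v$, Poisson's formula shows that the $i$-th component of $\mathcal Tv$ is a nonzero constant times $\delta_y^sG_i(y)/(\rho_i-|y|^2)$. Here $G_i$ is the harmonic extension from $\Gamma_i$ of $\sum_j\nabla u_j^{(i)}\cdot\nabla u_{D(0)}[v_j]^{(i-1)}$, that is,
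$$G_i=\sum_{j,\beta}(\partial_\beta u_j^{(i)})(X^{\rho_i})\big(\partial_\beta a_{i-1}[v_j]+\mathcal K_{\rho_i}\partial_\beta b_{i-1}[v_j]\big). \tag{7}$$
The norm of this component is thus comparable to $\|G_i\|_{H(B_1)}$.

Introduce the compact set
$$\mathcal P=\{(z,\zeta)\in\mathbb C^n\times\mathbb C^n:\ z\cdot z=\zeta\cdot\zeta=0,\ 2z\cdot\zeta=1,\ |z|+2|\zeta|\le C_0-1\}.$$
The configuration is *elliptic* if, for each $(z,\zeta)\in\mathcal P$, the vectors $\zeta\cdot\nabla u^{(i)}(z+\rho_i\zeta)$, $i=2,4,\dots,M$, span $\mathbb C^N$.

**Proposition 5.** *For an elliptic configuration, the first $M$ components of $\mathcal T$ form an operator with closed range and finite-dimensional kernel. If moreover $\ker\mathcal T=Z(h)$, the configuration is flexible.*

*Proof.* Normalise $v(0)=0$ and put $g=2(E+\alpha)v$. Then $\partial_\beta v=A_\beta g$, and $\|g\|_{H(B_1)}$ is comparable to $\|v\|_V$. By (6) and (7), up to a nonzero factor and a compact operator,
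$$G_i=\sum_j\mathsf M_{ij}g_j,\qquad \mathsf M_{ij}=\sum_\beta(\partial_\beta u_j^{(i)})(X^{\rho_i})A_\beta .$$

For every $\rho>0$, the operators $X^\rho_\beta$ commute and $\sum_\beta(X^\rho_\beta)^2=\rho$, because they represent multiplication on a sphere. Hence the $A_\beta$ commute, and so do the $A'_\beta$. A computation on homogeneous polynomials gives
$$(2E+n)(A_\beta A'_\gamma-A'_\gamma A_\beta)=\delta_{\beta\gamma}-2A'_\beta A_\gamma-2A'_\gamma A_\beta ,$$
so the mixed commutators are compact.

The classes of $A_\beta$ and $A'_\beta$ modulo compact operators therefore generate a commutative unital Banach algebra. Each character of this algebra sends $(A',A)$ to some $(z,\zeta)\in\mathcal P$. It then sends $\mathsf M_{ij}$ to $\zeta\cdot\nabla u_j^{(i)}(z+\rho_i\zeta)$. By ellipticity no character annihilates all $N\times N$ minors of $\mathsf M$, so these minors generate the unit ideal. Cramer's rule gives a left inverse of $\mathsf M$ modulo compact operators.

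This proves the first assertion. The second follows from the closed range theorem. ∎

Say that a holomorphic $N$-tuple $g$ is *nondegenerate at* $(z,\zeta)$ if the vectors $(\zeta\cdot\nabla)^lg(z)$, $l\ge1$, span $\mathbb C^N$. Fix a real point $x_*$ with $|x_*|=1/2$. A tuple harmonic on $\Sigma_\kappa$ with zero flux is *nondegenerate* if it is so at the following pairs:

- $(z+R^2\zeta,\zeta)$, for all $(z,\zeta)\in\mathcal P$;
- $(x_*,\zeta)$, for all unit null vectors $\zeta$.

These pairs form a compact set, so nondegeneracy is an open condition.

If $g$ is nondegenerate and $(z,\zeta)\in\mathcal P$, then the vectors $\zeta\cdot\nabla g(z+\rho\zeta)$, $\rho\in I$, span $\mathbb C^N$ by analyticity. By compactness, finitely many values of $\rho$ suffice for all of $\mathcal P$. This gives the following criterion.

**(E)** *If $g$ is nondegenerate, there are $\rho_2<\rho_4<\dots<\rho_M$ in $I$ such that a configuration with these radii is elliptic whenever all $u^{(i)}$, $i$ even, are close enough to $g$ on $\Sigma_\kappa$.*

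## 6. A flexible configuration

All the preceding notions are transported by similarities $x\mapsto x_0+rx$. We then speak of the *position* $(x_0,r)$.

Choose distinct unit vectors $e_1,\dots,e_m$, and set
$$r_0=\kappa/8,\qquad x_\gamma=-\kappa r_0e_\gamma .$$
We use the *inner position* $(0,r_0)$ and the *outer positions* $(x_\gamma,1)$. An inner configuration lies in $B_{2r_0}\Subset B(x_\gamma,\kappa/2)$, so it can serve as a core in each outer position.

For $\gamma'\ne\gamma$ we have $|x_\gamma+e_\gamma-x_{\gamma'}|=|(1-\kappa r_0)e_\gamma+\kappa r_0e_{\gamma'}|<1$. We now fix $R$ so close to $1$ that the compact caps
$$\mathcal C_\gamma=x_\gamma+\{|x|\le R,\ x\cdot e_\gamma\ge R^{-2}\}\quad\text{satisfy}\quad\mathcal C_\gamma\subset B(x_{\gamma'},1)\ \text{ for all }\gamma'\ne\gamma. \tag{8}$$

**Lemma 6.** *There is a finite union $U\Subset B_{\kappa r_0/2}$ of balls with disjoint closures such that $u_U[h]$ is nondegenerate in all $m+1$ positions.*

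*Proof.* Let $\theta=(z,\zeta,c)$, where $(z,\zeta)$ ranges over the pairs to be tested and $c\in\mathbb C^N$ is a unit vector. These $\theta$ form finitely many compact subsets of $\mathbb R^{n_0}$, with $n_0=4n+2N$. Let $U_t$ be a union of balls of volumes $t_q$ centred at points $y_q$, and put
$$f(t,\theta)=\big((\zeta\cdot\nabla)^l\,c\cdot u_{U_t}[h](z)\big)_{1\le l\le l_1}.$$
By (F2), $f$ and $\partial_tf$ extend continuously to $t=0$.

We claim that for each $\theta$ one can choose the centres and $l_1$ so that either $f(0,\theta)\ne0$, or $\partial_tf(0,\theta)$ has real rank greater than $n_0$.

The first alternative can be achieved unless the nonconstant polynomial $g=c\cdot h$ is constant on the line $z+\mathbb C\zeta$. Suppose it is. Along this line, the derivative with respect to the volume of a ball at $y$ is a nonzero multiple of
$$\tau\mapsto\frac{(z-y+\tau\zeta)\cdot\nabla g(y)}{\big((z-y)\cdot(z-y)+2\tau\,\zeta\cdot(z-y)\big)^{n/2}} .$$
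For generic $y$, both $\zeta\cdot(z-y)$ and $(z-y)\cdot\nabla g(y)$ are nonzero. The function is then singular at the zero of its denominator. For $n\ge3$ this holds because $n/2>1$. For $n=2$, constancy of $g$ on a null line forces $\zeta\cdot\nabla g\equiv0$, so the numerator is independent of $\tau$.

The singular point is a nonconstant rational function of $y$. Hence these functions span an infinite-dimensional space modulo constants, which proves the claim.

Both alternatives are open in $(t,\theta)$, and they persist when centres are added or $l_1$ is increased. By compactness, one choice works for all $\theta$ and all small $t$. For small positive $t$, the relevant zeros of $f$ thus lie in countably many $C^1$ manifolds of dimension $\dim t-1$. Their projection to $t$-space has measure zero. Any small positive $t$ outside this projection works. ∎

**Proposition 7.** *There is a flexible configuration $D_0(p)$ in the inner position such that $u_{D_0(0)}[h]$ is nondegenerate in every outer position.*

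*Proof.* Take the core of Lemma 6, choose radii by (E), and add a sufficiently thin shield $S$. Under thinning the total fields converge in energy, so Lemma 3 gives convergence of their continuations in the even layers. Hence, with $u=u_{U\cup S}[h]$:

1. the configuration is elliptic;
2. $u^{(0)}$ is nondegenerate in the inner position;
3. $u$ is nondegenerate in the outer positions.

Fix $S$, and rescale the inner position to $(0,1)$ for the rest of this proof. Consider all cores that are finite unions of balls with disjoint closures and satisfy 1–3. Let $t$ vary the volumes of all the balls. Choose such a core $U$ for which $\dim\ker\mathcal T$ is minimal. By Proposition 5, it suffices to show that each $v\in\ker\mathcal T$ lies in $Z(h)$.

*Step 1: adding a ball.* Add a ball of small volume $\varepsilon$ at a point $y\in B_{\kappa/2}\setminus\overline U$. Properties 1–3 persist. By (F2), Lemma 3 and (7), the old components of $\mathcal T$ change by $O(\varepsilon)$ in operator norm. There is one new component, and it converges to
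$$v\mapsto c_*\sum_j\nabla u_j(y)\cdot\nabla\hat v_j(y).$$
For operators with closed range and finite-dimensional kernel, the dimension of the kernel is upper semicontinuous. By minimality, this functional therefore vanishes on $\ker\mathcal T$, and the enlarged core is also minimal. Since $y$ was arbitrary, analyticity gives
$$\sum_j\nabla u_j\cdot\nabla\hat v_j=0\quad\text{in }B_1\setminus\overline U. \tag{9}$$
The same identity holds for the enlarged core and its kernel.

*Step 2: differentiating (9).* As $\mathcal T$ has closed range, unit vectors of the new kernel lie within $O(\varepsilon)$ of the old kernel. The two kernels have equal dimension. So for $v\in\ker\mathcal T$ there is $v^\varepsilon=v+O(\varepsilon)$ in the new kernel.

Subtract the two identities (9), divide by $\varepsilon$, and use (F2). Along a subsequence, the terms that are harmonic near $y$ converge. We conclude that
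$$\sum_{\beta,\gamma}\partial_\beta\partial_\gamma\Phi(x-y)\,Y_{\beta\gamma}(x),\qquad Y_{\beta\gamma}(x)=\partial_\beta u(x)\cdot\partial_\gamma\hat v(y)+\partial_\beta\hat v(x)\cdot\partial_\gamma u(y),$$
extends analytically across $x=y$. With $\xi=x-y$, this means
$$n\sum\xi_\beta\xi_\gamma Y_{\beta\gamma}-|\xi|^2\sum Y_{\beta\beta}=|\xi|^{n+2}\varphi(\xi)$$
for an analytic $\varphi$. Square this identity and complexify it. It follows that $\sum\zeta_\beta\zeta_\gamma Y_{\beta\gamma}(y+\tau\zeta)=0$ for null $\zeta$ and small $\tau$.

Put $\mathbf u_l=(\zeta\cdot\nabla)^lu$ and $\mathbf v_l=(\zeta\cdot\nabla)^l\hat v$. We have proved the case $l'=1$ of
$$\mathbf u_l\cdot\mathbf v_{l'}+\mathbf v_l\cdot\mathbf u_{l'}=0\qquad(l,l'\ge1). \tag{10}$$
It holds on all of $B_1\setminus\overline U$ by analyticity. Applying $\zeta\cdot\nabla$ gives the general case by induction on $l'$.

*Step 3: rigidity.* For $x$ near $x_*$ and every null $\zeta$, the vectors $\mathbf u_l$ span $\mathbb C^N$. By (10), there is a unique matrix $\Theta(x,\zeta)$ with $\mathbf v_l=\Theta\mathbf u_l$ for all $l$, and it is antisymmetric. It is analytic in $x$ and holomorphic on the projective quadric of null directions. Applying $\zeta\cdot\nabla$ to $\mathbf v_l=\Theta\mathbf u_l$ gives $\zeta\cdot\nabla\Theta=0$.

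If $n\ge3$, the quadric is compact and connected, so $\Theta$ does not depend on $\zeta$. Null vectors span $\mathbb C^n$, so $\Theta$ is constant and $\nabla\hat v=\Theta\nabla u$. We may replace $\Theta$ by its real part.

If $n=2$, fix $\zeta=(1,-\mathrm i)$. By harmonicity, $\bar\zeta\cdot\nabla$ annihilates $\mathbf u_l$ and $\mathbf v_l$, and hence also $\Theta$. So $\Theta$ is constant. Now (9) reads $\bar{\mathbf u}_1\cdot(\Theta+\Theta^*)\mathbf u_1=0$. Differentiating gives $\bar{\mathbf u}_{l'}\cdot(\Theta+\Theta^*)\mathbf u_l=0$ for all $l,l'$. Thus $\Theta^*=-\Theta$, and together with antisymmetry this makes $\Theta$ real.

In both cases $\hat v-\Theta u$ is constant on $B_1\setminus\overline U$, with $\Theta$ real and antisymmetric. Taking regular parts and using the injectivity of $a_0[\cdot]$ gives $v=\Theta h$. ∎

## 7. Crossing shields with the same data

Let $\Theta_\iota$ be a basis of the real antisymmetric matrices. Choose functionals $\lambda_\iota$, each a finite combination of derivatives of positive order at $0$, with $\lambda_\iota(\Theta_{\iota'}h)=\delta_{\iota\iota'}$. For a functional $f$ on tuples of polynomials put
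$$\Pi f=f-\sum_\iota f(\Theta_\iota h)\lambda_\iota .$$
In each of our positions, $\Pi$ is a bounded projection of $(V^N)^*$ onto $Z(h)^\perp$. For $\tilde h$ near $h$, the matrix $\lambda_\iota(\Theta_{\iota'}\tilde h)$ is invertible. Hence
$$f\in Z(\tilde h)^\perp\ \text{ and }\ \Pi f=0\quad\Longrightarrow\quad f=0. \tag{11}$$

**Proposition 8.** *There are flexible configurations $D_\gamma(p)$ in the positions $(x_\gamma,1)$, $1\le\gamma\le m$, such that the functionals $F_\gamma(0,h)$ agree on polynomials.*

*Proof.* Let $u=h+w=u_{D_0(0)}[h]$. By Lemma 3, $w$ continues harmonically from the exterior to $|x|>\kappa r_0$, and hence to $|x-x_\gamma|>2\kappa r_0$.

*Matching the data.* Choose a shield $S_\gamma$ centred at $x_\gamma$, with radii given by (E). Continue $u$ inwards through it by Lemma 3(a), with $\kappa'=2\kappa r_0$. In the innermost layer we obtain a field $\tilde h+\tilde w$ whose decaying part $\tilde w$ is harmonic for $|x|>r_0/2$. Under thinning, $(\tilde h,\tilde w)\to(h,w)$.

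It follows that the functional $\tilde f(v)=\sum_j[\tilde w_j,v_j]$, computed on $|x|=3r_0/4$, tends to $F_0(0,h)$ in the dual norm of the inner position. The flux of $\sigma(u_j\nabla u_l-u_l\nabla u_j)$ is conserved through the shield and vanishes outside it. So $\tilde f\in Z(\tilde h)^\perp$.

We use Graves' theorem [10]: a $C^1$ map between Banach spaces with surjective derivative is locally surjective, uniformly under small $C^1$ perturbations. By Propositions 4 and 7 it applies to $\Pi F_0(\cdot,\tilde h)$. For a thin enough shield we obtain a small $p_\gamma$ such that $\Pi F_0(p_\gamma,\tilde h)=\Pi\tilde f$ and $\Pi\partial_pF_0(p_\gamma,\tilde h)$ is still onto. By (11), $F_0(p_\gamma,\tilde h)=\tilde f$.

Thus $D_0(p_\gamma)$ scatters $\tilde h$ into $\tilde w$. Consequently
$$D_\gamma(0):=D_0(p_\gamma)\cup S_\gamma$$
scatters $h$ into $w$ outside the shield, and $w$ is independent of $\gamma$. By (E), this set with core $D_0(p_\gamma)$ is elliptic if the shield is thin enough.

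*Flexibility.* Since $\Pi\partial_pF_0(p_\gamma,\tilde h)$ is onto, the space of tuples annihilated by the range of $\partial_pF_0(p_\gamma,\tilde h)$ has dimension at most $\dim Z(h)$. It contains $Z(\tilde h)$, so it equals $Z(\tilde h)$.

By Proposition 5, the components of $\mathcal T$ belonging to the outer shield have a finite-dimensional kernel. If $v$ is in this kernel but not in $Z(h)$, then $a_0[v]\notin Z(\tilde h)$, because $a_0[h]=\tilde h$. So some direction $p'$ satisfies $(\partial_pF_0(p_\gamma,\tilde h)p')(a_0[v])\ne0$. By (F1), this number is the derivative of $F_\gamma(\cdot,h)(v)$ under the corresponding deformation of the core.

Finitely many directions $p^q$ therefore reduce the kernel to $Z(h)$. With the cores $U_t=D_0(p_\gamma+\sum_qt_qp^q)$, the configuration is flexible by Proposition 5. ∎

## 8. Proof of Theorem 1

**Step 1: reduction to nearly polynomial fields.** Assume that $B$ is centred at $0$. The harmonic functions in $\Omega$ with the prescribed data span a finite-dimensional space modulo constants. Choose $l_0\ge1$ so that taking the Taylor terms of degrees $1,\dots,l_0$ at $0$ is injective on this space.

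Adding measurements only strengthens the theorem. After adding the data of suitable polynomials, the space has a basis
$$g_j=h_j+O(|x|^{l_0+1}),\qquad 1\le j\le N,$$
where the $h_j$ form a homogeneous basis of the polynomials of degrees $1,\dots,l_0$. The rescaled functions $h^r_j(x)=r^{-\deg h_j}g_j(rx)$ are harmonic on $\Omega/r$ and converge locally uniformly to $h_j$ as $r\to0$.

Apply Proposition 8 to $h$. Let $F^0$ be the common value of the $F_\gamma(0,h)$. Put $F'_\gamma=\partial_pF_\gamma(0,h)$, and let $V_\gamma$ be the space $V$ in position $(x_\gamma,1)$. We now choose small numbers $\varrho$, $\eta$ and $r$, in this order.

**Step 2: surgery.** Let $\mathcal N_\gamma$ be the neighbourhood given by Proposition 4(b) for the direction $e_\gamma$. Fix a smaller neighbourhood $\mathcal N'_\gamma\Subset\mathcal N_\gamma$ of the same compact set.

The set $D_\gamma(0)$ is a finite union of balls and of shells bounded by radial graphs, with disjoint closures. All of them except the shells of $S_\gamma$ lie in $B(x_\gamma,1/2)$. Cut a thin radial channel through each shell, inside $\mathcal N'_\gamma$, and round the corners. Every piece now has closure diffeomorphic to a closed ball.

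The complement of finitely many disjoint smoothly embedded closed balls is connected. So we can join the inner pieces one at a time by thin tubes in $B(x_\gamma,1/2)$. Then join the result to the first outer shell, and each outer shell to the next, by tubes in $\mathcal N'_\gamma$ along a ray that avoids the outer channels.

Each step is a boundary connected sum. We obtain a smooth domain $\widetilde D_\gamma$ whose closure is diffeomorphic to a closed ball. It differs from $D_\gamma(0)$ only in a subset of $\mathcal N'_\gamma$ of volume at most $\eta^2$.

For $\|p\|\le\varrho$ there are diffeomorphisms $\psi_p$, $C^1$-close to the identity, with $\psi_p(D_\gamma(0))=D_\gamma(p)$. They are radial near the outer shield and are the given diffeomorphisms near the core. They depend continuously on $p$ in the weak-\* topology, because $P_\mu$ and its derivatives do. Put $\widetilde D_\gamma(p)=\psi_p(\widetilde D_\gamma)$. This domain differs from $D_\gamma(p)$ in a subset of $\mathcal N_\gamma$ of volume $O(\eta^2)$.

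**Step 3: splitting the error.** Let $\mathcal X$ be the set of harmonic tuples $\tilde h$ on $B_4$ with $\sup|\tilde h-h|\le\eta$. It is convex, and compact for locally uniform convergence. For $\tilde h\in\mathcal X$, define a functional $\mathcal R_\gamma(p,\tilde h)$ on tuples of polynomials by
$$\sum_j\mathcal B_{\widetilde D_\gamma(p)}(\tilde h_j,v_j)=\big(F^0+F'_\gamma p+\mathcal R_\gamma(p,\tilde h)\big)(v). \tag{12}$$
By Proposition 4(a), the functional $F_\gamma(p,\tilde h)-F^0-F'_\gamma p$ has norm at most $o(\varrho)+C\eta$ on $V^N_\gamma$. By (2), the energy estimate and Proposition 4(b), the surgery contributes at most $C\eta\|v\|_{\mathcal V(x_\gamma+K_{e_\gamma})}$.

A point $x\in K_e$ with $x\cdot e<R^{-2}$ lies in $B_1$ and satisfies $\operatorname{dist}(x,\partial K_e)\le C(1-|x|)$. Indeed, if $|x|\ge1/R$, then $x/|x|\in\partial K_e$. Therefore
$$|\mathcal R_\gamma(v)|\le(o(\varrho)+C\eta)\|v\|_{V_\gamma}+C\eta\sup_{\mathcal C_\gamma}|\nabla v| .$$
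By Hahn–Banach, $\mathcal R_\gamma=\mathcal R'_\gamma+\mathcal R''_\gamma$, where the two summands are bounded by the first and second terms respectively. By (8), $\mathcal R''_\gamma$ has norm $O(\eta)$ on $V^N_{\gamma'}$ for every $\gamma'\ne\gamma$.

Flexibility and the open mapping theorem now give $p'_\gamma$ with
$$F'_\gamma p'_\gamma=-\Pi\mathcal R'_\gamma+\sum_{\gamma'\ne\gamma}\Pi\mathcal R''_{\gamma'},\qquad\|p'_\gamma\|\le C(o(\varrho)+\eta).$$
Fix $\varrho$, and then $\eta$, so that the last bound is at most $\varrho$ and (11) holds on $\mathcal X$. We have shown that for all $p_1,\dots,p_m$ of norm at most $\varrho$ and all $\tilde h\in\mathcal X$, there are $p'_1,\dots,p'_m$ of norm at most $\varrho$ such that
$$F'_\gamma p'_\gamma+\Pi\mathcal R_\gamma(p_\gamma,\tilde h)\quad\text{is independent of }\gamma. \tag{13}$$
The common value is $\sum_{\gamma'}\Pi\mathcal R''_{\gamma'}$.

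**Step 4: the boundary condition.** Let $w$ be the tuple of fields scattered by $\widetilde D_1(p_1)$ from $\tilde h$. Let $\mathcal H_rw$ be the harmonic tuple in $\Omega/r$ with the same Dirichlet data as $w$. In the Neumann case, match the Neumann data instead and normalise the value at $0$ to be zero. This is possible because $w$ has zero flux.

The function $w(\cdot/r)$ is $O(r^{n-1})$ in $C^1$ near $\partial\Omega$, uniformly in $p_1$ and $\tilde h$. Hence $\mathcal H_rw=O(r^{n-1})$ on $B_4$. Fix $r$ so small that $B_{4r}\Subset B$ and $h^r-\mathcal H_rw\in\mathcal X$ for all $p_1$ and $\tilde h$.

**Step 5: the fixed point.** Consider the product of $\mathcal X$ with the $m$ balls $\{\|p_\gamma\|\le\varrho\}$, each ball carrying the weak-\* topology. This is a compact convex subset of a locally convex Hausdorff space. To a point $(p,\tilde h)$ assign the set of all $(p',\tilde h')$ in this product such that $p'$ satisfies (13) and $\tilde h'=h^r-\mathcal H_rw$.

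These sets are nonempty and convex. The graph of the assignment is closed: on each tuple of polynomials, both terms of (13) are continuous, by (12) and because $F'_\gamma$ is an adjoint; and $\mathcal H_rw$ is continuous too. The Kakutani–Fan–Glicksberg theorem states that such a set-valued map has a fixed point $(p,\tilde h)$.

At this point, (13) and $\Pi F'_\gamma=F'_\gamma$ show that the $m$ functionals (12) have the same image under $\Pi$. They all annihilate $Z(\tilde h)$, so they are equal by (11). Thus all the domains $\widetilde D_\gamma(p_\gamma)$ scatter $\tilde h$ into the same field $w$ outside $B_2$.

Since $\tilde h=h^r-\mathcal H_rw$, the total fields extend to solutions on $\Omega/r$. Outside $B_2$ they all equal $h^r-\mathcal H_rw+w$, which has the prescribed data of $h^r$. By scaling and linearity, the domains
$$D_\gamma=r\,\widetilde D_\gamma(p_\gamma)$$
give the same solution in $\Omega\setminus B$ for every prescribed datum.

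Finally, the convex hulls of the sets $D_\gamma(0)$ are balls with different centres, so these sets differ pairwise by positive measure. For small $\varrho$ and $\eta$, the domains $\widetilde D_\gamma(p_\gamma)$ are close to them in measure, and so they are distinct. ∎
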